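\documentclass[12pt, a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{propos}[theo]{Proposition}
\newtheorem{fact}[theo]{Fact}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{question}[theo]{Question}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\PMP}{\mathrm{PMP}}
\newcommand{\ct}{\mathbin{\lrcorner}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Palm}{Palm}
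\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Actions of random groups on $L_p$ lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Scielzo proved that the actions of an amenable group on atomless $L_p$ lattices have a model companion, and asked what happens for other groups. We show that a generic finitely presented group has none. At every density $0<d<1/2$, with overwhelming probability, a Gromov random group has no model companion for its actions on $L_p$ lattices, nor for its probability measure-preserving actions. The same holds for all lattices in $\mathrm{SO}(n,1)$ when $n$ is large. The obstruction is a twisted cochain complex on a thick hyperbolic building, and it is carried over to random groups by a measured embedding of the building.
\end{abstract}

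\maketitle
\tableofcontents

\section{Introduction}

The Rokhlin lemma can be read as a theorem of model theory. It implies that an aperiodic measure-preserving transformation is \emph{existentially closed}: every finite configuration of sets that occurs in an extension can be reproduced, up to a small error, in the original system. Aperiodicity is expressible in continuous logic, so the existentially closed transformations form an axiomatisable class. When this happens for an inductive theory, the theory of its existentially closed models is called its \emph{model companion}.

Let $G$ be a countable group and fix $1\le p<\infty$. We write $\PMP_G$ for the theory of measure-preserving actions of $G$ on probability algebras, and $T_G$ for the theory of actions of $G$ by automorphisms on atomless $L_p$ lattices, which correspond to non-singular actions. A model companion of $\PMP_G$ was found by Berenstein and Henson for amenable groups (see the introduction of \cite{GST}), and by Berenstein, Henson and Ibarluc\'ia for free groups \cite{BHI}. Both results are contained in the following theorem of Goldbring, Seward and Tucker-Drob, where $\Prob_G(A^G)$ is the space of shift-invariant probability measures on $A^G$ with the weak* topology.

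\begin{theo}[\cite{GST}]\label{gst}
The theory $\PMP_G$ has a model companion if and only if the projection
\begin{equation}\label{projection}
\Prob_G\bigl((A\times B)^G\bigr)\longrightarrow \Prob_G(A^G)
\end{equation}
is open for all finite sets $A$ and $B$. This is the case when $G$ is approximately treeable.
\end{theo}

These authors point out that no group was known for which the model companion fails to exist, and the problem is still listed as open in \cite{Iba}. For $L_p$ lattices, Scielzo \cite{Sci} proved a non-singular Rokhlin lemma and deduced that $T_G$ has a model companion whenever $G$ is amenable. His paper ends by asking whether $T_G$ has one when $G$ is not amenable.

We show that the answer to both questions is negative for almost every finitely presented group, in the sense of Gromov's density model \cite{Gro}. Fix $m\ge2$ and $0<d<1/2$. A \emph{random group} at density $d$ and length $\ell$ has $m$ generators and $\lfloor(2m-1)^{d\ell}\rfloor$ relators, chosen independently and uniformly among the reduced words of length $\ell$. A property holds \emph{with overwhelming probability} if its probability tends to $1$ as $\ell\to\infty$. Above density $1/2$ the group has at most two elements, so the range in the next theorem is the natural one.

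\begin{theo}\label{main}
Let $m\ge2$ and $0<d<1/2$, and let $G$ be a random group at density $d$. With overwhelming probability, $T_G$ has no model companion for any $1\le p<\infty$, and neither has $\PMP_G$.
\end{theo}

The reason is neither property (T) nor the presence of large commuting subgroups. Random groups are hyperbolic, and for $d<1/6$ they act properly on CAT(0) cube complexes \cite{OW}. In fact the obstruction already occurs in real hyperbolic geometry. Let $H_{k,q}$ be the \emph{polygon product}
\[
H_{k,q}=\bigl\langle\, z_i\ (i\in\ZZ/k)\ \bigm|\ z_i^q=[z_i,z_{i+1}]=1\,\bigr\rangle .
\]

\begin{theo}\label{second}
Neither $T_G$ nor $\PMP_G$ has a model companion in the following cases:
\begin{enumerate}
\item $G=H_{k,q}$, where $k\ge6$ is even and $q$ is large enough in terms of $k$;
\item $G$ is a lattice in $\mathrm{SO}(n,1)$, $\mathrm{SU}(n,1)$ or $\mathrm{Sp}(n,1)$, where $n$ exceeds an absolute constant.
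\end{enumerate}
\end{theo}

By contrast, the lattices of $\mathrm{SO}(2,1)$ are treeable, so Theorem~\ref{gst} applies to them.

Our first task, in Section~\ref{sec:polygon}, is to show that projections of the form \eqref{projection} need not be open for $H_{k,q}$. On the hyperbolic building of this group we construct a cochain complex with coefficients in formal series over a finite field, and a constant $2$-cochain $c$. The cochains $t^Mc$ tend to zero, and openness would give them primitives without poles on most of the building. We prove that every invariant random subcomplex of high density contains a part on which there is no such primitive. Small $2$-cocycles were used to obstruct lifting properties of C*-algebras by Ioana, Spaas and Wiersma \cite{ISW}, who rely on property (T). Here the rigidity comes instead from linear algebra in the links. It is a variant of the bipartite rigidity of Kalai, Nevo and Novik \cite{KNN}, and its use was suggested by the tensor codes of \cite{DELLM} and the Morse theory of \cite{BB}.

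Our second task, in Section~\ref{sec:embed}, is to move this obstruction to other groups. We use random embeddings, in the sense of Monod \cite{Mon}. We show that openness passes to randomly embedded groups, and that for a suitable $k$ and any fixed $q$ the group $H_{k,q}$ embeds randomly in a random group (Theorem~\ref{embedding theorem}). This may be compared with the theorem of Gaboriau and Lyons \cite{GL} that free groups embed randomly in all non-amenable groups.

In Section~\ref{sec:model} we check that a model companion of $T_G$ forces openness, and deduce Theorems~\ref{main} and~\ref{second}.

\section{Invariant measures for polygon products}\label{sec:polygon}

It will be convenient to allow $A$ to be infinite in \eqref{projection}. By an \emph{alphabet} we mean a compact, metrisable, totally disconnected space.

\begin{defin}
A countable group $G$ has the \emph{open mapping property} if \eqref{projection} is open for every alphabet $A$ and every finite set $B$. Equivalently, whenever $\mu_n\to\mu$ in $\Prob_G(A^G)$ and $U$ is a neighbourhood of a measure projecting to $\mu$, some $\mu_n$ is the projection of an element of $U$.
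\end{defin}

The aim of this section is to show that $H_{k,q}$ does not have this property when $q$ is large. Throughout, $k=2N$ with $N\ge3$, and $H=H_{k,q}$.

\subsection{A twisted complex on a hyperbolic building}

For $i\in\ZZ/k$, let $H_i=\langle z_i\rangle$. We call $i$ a \emph{type}, and say that $i$ and $i\pm1$ are \emph{adjacent}. Bourdon's building $\cB$ is the polygonal complex with one $k$-gonal face for each $h\in H$, whose sides and corners are the cosets
\[
e_i(h)=hH_i,\qquad v_i(h)=hH_iH_{i+1}.
\]
The side $e_i(h)$ runs from $v_{i-1}(h)$ to $v_i(h)$. The faces containing an edge or a vertex are the elements of the corresponding coset, and $H$ acts on $\cB$ on the left. The \emph{length} $|h|$ is the least number of elements of $\bigcup_iH_i$ with product $h$.

\begin{fact}[\cite{Bou}, \cite{Gre}]\label{building}\leavevmode
\begin{enumerate}
\item The complex $\cB$ is contractible.
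\item Each coset $hH_i$ or $H_ih$ has a unique shortest element, and its other elements are longer by exactly one.
\item For each $h$ there are at most two types $i$ such that $h$ is not the shortest element of $hH_i$. If there are two, they are adjacent.
\end{enumerate}
\end{fact}

The \emph{colour} of an edge of type $i$ is the $j\in\{1,\dots,N\}$ congruent to $i$ modulo $N$, so opposite sides of a face have the same colour. A \emph{wall} of colour $j$ is a left coset of $W_j=\langle H_j,H_{j+N}\rangle$. Each face $h$ lies in one wall $hW_j$ of each colour, and each edge lies in one wall of its own colour.

We attach binary strings of length $N$ to the corners of a face by setting
\[
\eps(i)=1^i0^{N-i},\qquad \eps(N+i)=0^i1^{N-i}\qquad(0\le i\le N).
\]
These $k$ strings are distinct, and $\eps(i-1)$ and $\eps(i)$ differ exactly at the colour of the side $e_i$. As $N\ge3$, the string $010\cdots0$ is not among them.

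Let $\FF$ be a finite field of characteristic $2$, and let $V=(\FF^2)^{\otimes N}$, with one factor for each colour. We index the standard basis of $\FF^2$ by $\{0,1\}$ and that of $V$ by $\{0,1\}^N$. We write $c\in V$ for the basis vector with index $010\cdots0$. Let $t$ be an indeterminate, and put
\[
D_0=\diag(1,t),\qquad D_1=\diag(t,1).
\]

Suppose that a matrix $\gamma(W)\in\mathrm{GL}_2(\FF)$ is given for each wall $W$. Let $R_j(h,i)$ be the operator that acts as $D_{\eps_j(i)}\gamma(hW_j)$ on the $j$-th factor of $V$, and as the identity on the others. If $e=e_i(h)$ has colour $j$, and $v=v_{i'}(h)$ with $i'\in\{i-1,i\}$ is one of its ends, we set
\[
\rho_{v,e}=R_j(h,i'),\qquad \rho_{e,h}=\prod_{j'\ne j}R_{j'}(h,i).
\]
The first operator does not depend on the choice of $h\in e$. The product $\rho_{e,h}\rho_{v,e}=\prod_{j'}R_{j'}(h,i')$ is the same for the two sides $e$ of $h$ at $v$. Hence the formulas
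\[
\delta y(e)=\sum_{v\text{ end of }e}\rho_{v,e}\,y(v),\qquad
\delta\alpha(h)=\sum_{e\text{ side of }h}\rho_{e,h}\,\alpha(e)
\]
satisfy $\delta\delta=0$. We shall apply them to cochains with values in the power series $V[[t]]$, and in the compact group $\cV=V^{\ZZ}$ of two-sided series $\sum_{n\in\ZZ}a_nt^n$.

\begin{lemma}\label{exact}
With coefficients in $\cV$, every $2$-cochain is of the form $\delta\sigma$, and every $1$-cochain $\sigma$ with $\delta\sigma=0$ is of the form $\delta y$.
\end{lemma}
\begin{proof}
The operators $\rho$ are invertible on $\cV$, so they define a local system on $\cB$. Since $\cB$ is contractible, this local system is trivial and has no cohomology in positive degree.
\end{proof}

Over $V[[t]]$ the complex behaves quite differently, because modulo $t$ it breaks into finite pieces. We now describe them. The link of a vertex $v$ is the complete bipartite graph $K_{q,q}$. To avoid confusion, we speak of its \emph{nodes}, which are the edges at $v$, and of its \emph{arcs}, which are the faces at $v$.

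Let $v=v_i(h)$, and let $e$ and $e'$ be the sides of $h$ at $v$. For each colour $j$, row number $\eps_j(i)$ of $\gamma(hW_j)$ is a linear form on the $j$-th factor of $V$. We write $\xi_e$ and $\xi_{e'}$ for the forms belonging to the colours of $e$ and $e'$, and $\zeta_{ee'}$ for the tensor product of the other $N-2$ forms. The form $\xi_e$ depends only on $v$ and $e$. For $Y\in V$, we write $\xi_e\ct Y$ for the contraction of $Y$ with $\xi_e$, which is a tensor in the remaining $N-1$ factors.

A bar denotes reduction modulo $t$. If $\alpha$ is a $1$-cochain and $e$ has colour $j$, the \emph{$v$-half} of $\bar\alpha(e)$ is its contraction with coordinate number $\eps_j(i)$ in the $j$-th factor. The vector $\bar\alpha(e)$ is determined by its halves at the two ends of $e$.

\begin{lemma}[reduction modulo $t$]\label{reduction}
Let $y$ and $\alpha$ take values in $V[[t]]$, and let $v=v_i(h)$, $e$ and $e'$ be as above.
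\begin{enumerate}
\item The $v$-half of $\overline{\delta y}(e)$ is $\xi_e\ct\bar y(v)$.
\item If $x_e$ and $x_{e'}$ are the $v$-halves of $\bar\alpha(e)$ and $\bar\alpha(e')$, then the coordinate of $\overline{\delta\alpha}(h)$ with index $\eps(i)$ is
$\langle\xi_{e'}\otimes\zeta_{ee'},x_e\rangle+\langle\xi_{e}\otimes\zeta_{ee'},x_{e'}\rangle$.
\item The coordinate of $\overline{\delta\alpha}(h)$ with index $010\cdots0$ is zero.
\end{enumerate}
\end{lemma}
\begin{proof}
Modulo $t$, the matrices $D_0$ and $D_1$ are the projections onto the two coordinate axes. So each end of $e$ contributes only to its own half of $\overline{\delta y}(e)$, which gives (1). For the same reason, the image of $\bar\rho_{e_i(h),h}$ is spanned by the basis vectors with indices $\eps(i-1)$ and $\eps(i)$. This gives (3), and shows that only $e$ and $e'$ contribute to the coordinate $\eps(i)$. Their contributions are the two terms in (2).
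\end{proof}

\subsection{Rigid subgraphs of links}

\begin{defin}
A subgraph of the link of $v$ is \emph{rigid} if every family of tensors $(x_e)$, indexed by its nodes and satisfying
\begin{equation}\label{link equation}
\langle\xi_{e'}\otimes\zeta_{ee'},x_e\rangle=\langle\xi_{e}\otimes\zeta_{ee'},x_{e'}\rangle
\end{equation}
along all its arcs, is of the form $x_e=\xi_e\ct Y$ for a single $Y\in V$.
\end{defin}

If $P$ is a set of edges at $v$ and $\cF$ is a set of faces, we write $\Gamma(P,\cF)$ for the subgraph of the link with node set $P$ whose arcs are the faces of $\cF$ with two sides in $P$.

\begin{defin}
A non-empty set $\cF$ of faces is a \emph{core} if at each vertex one can choose pairwise disjoint sets of edges, called \emph{blocks}, so that
\begin{enumerate}
\item at each corner of a face of $\cF$, the two sides lie in a common block;
\item the graph $\Gamma(P,\cF)$ is rigid for each block $P$.
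\end{enumerate}
\end{defin}

\begin{lemma}\label{no primitive}
If $\cF$ is a core and $M\ge0$, then no $1$-cochain $\alpha$ with values in $V[[t]]$ satisfies $\delta\alpha(h)=t^Mc$ for all $h\in\cF$.
\end{lemma}
\begin{proof}
For $M=0$ this is Lemma~\ref{reduction}(3). Suppose that $\alpha$ is a solution for some $M\ge1$. If $P$ is a block at $v$, the $v$-halves of $\bar\alpha$ satisfy \eqref{link equation} on $\Gamma(P,\cF)$, by Lemma~\ref{reduction}(2). They are therefore of the form $\xi_e\ct Y_P$.

Let $e$ be a side of a face of $\cF$. It lies in a unique block $P(v,e)$ at each end $v$, and we set
\[
\alpha_0(e)=\sum_{v\text{ end of }e}\rho_{v,e}\,Y_{P(v,e)} .
\]
The two sides at a corner of a face of $\cF$ use the same vector $Y_P$, so $\delta\alpha_0=0$ on $\cF$. By Lemma~\ref{reduction}(1), $\bar\alpha_0(e)$ and $\bar\alpha(e)$ have the same halves. Thus $(\alpha-\alpha_0)/t$, extended by zero to the other edges, takes values in $V[[t]]$ and is a solution for $M-1$. We conclude by induction.
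\end{proof}

We now show that cores are hard to destroy. Put $s=2^{N+1}k$. By the K\H{o}v\'ari--S\'os--Tur\'an theorem \cite{KST}, a subgraph of $K_{q,q}$ that contains no $K_{s,s}$ has $O(q^{2-1/s})$ arcs. We fix $q_0(k)\ge s$ such that, for $q\ge q_0(k)$, every such subgraph has at most $q^2/(4k)$ arcs.

\begin{defin}
A vertex $v$ is \emph{generic} for $\gamma$ if
\begin{enumerate}
\item for each node $e$ of its link, any $2^{N-1}$ of the $q$ forms $\xi_{e'}\otimes\zeta_{ee'}$ are linearly independent;
\item every copy of $K_{s,s}$ in its link is rigid.
\end{enumerate}
\end{defin}

The specialisation in the next proof is of the kind used for rigid partitions of graphs, see \cite{KLM}.

\begin{lemma}\label{generic}
Fix $k$ and $q$, and choose the matrices $\gamma(W)$ independently and uniformly. The probability that a given vertex is generic tends to $1$ as $|\FF|\to\infty$.
\end{lemma}
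\begin{proof}
The walls of the $2q$ edges at $v$, together with the other $N-2$ walls of each of the $q^2$ faces at $v$, are pairwise distinct. This can be seen in the quotient $\prod_iH_i$ of $H$. So the forms $\xi_e$ and the factors of the $\zeta_{ee'}$ are independent and uniform among non-zero forms. By the Schwartz--Zippel lemma, it is enough to show that each of the finitely many conditions holds outside the zero set of a non-zero polynomial over $\FF_2$ in their coefficients. For (1) the polynomial is a determinant, which is non-zero because the forms in question can be specialised to distinct coordinate forms.

For (2), we have a linear system in $2^Ns$ unknowns, whose solutions include the image of the map $Y\mapsto(\xi_e\ct Y)$. The graph is rigid as soon as this map is injective and the system has rank at least $2^Ns-2^N$. Both conditions say that some minor is non-zero, so it suffices to find one specialisation over $\FF_2$ for which the map is injective and the graph is rigid.

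Split the two parts of $K_{s,s}$ into equal halves $P_0\cup P_1$ and $P'_0\cup P'_1$. Let $\xi_e$ be coordinate number $a$ for $e\in P_a\cup P'_a$, which makes the map injective. Each of the four graphs between $P_a$ and $P'_b$ is a $K_{s/2,s/2}$. It splits into $s/4\ge2^{N-2}$ Hamiltonian cycles, by pairing consecutive cyclic matchings. In each of the four graphs, assign a different cycle to each $w\in\{0,1\}^{N-2}$, and let $\zeta_{ee'}$ be the coordinate $w$ on the arcs of that cycle. Along it, \eqref{link equation} reads $x_e(b,w)=x_{e'}(a,w)$. These coordinates thus have a common value $Y(a,b,w)$ for all $e\in P_a$ and $e'\in P'_b$, and the resulting tensor $Y$ induces the given solution.
\end{proof}

\begin{lemma}[existence of cores]\label{cores}
Let $q\ge q_0(k)$. Let $(\gamma,X)$ be a random pair with $H$-invariant law, where $X$ is a set of vertices that are generic for $\gamma$. If $\PP(v\notin X)<1/(2k)$ for every $v$, then with positive probability there is a core whose faces have all their corners in $X$.
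\end{lemma}
\begin{proof}
We construct the blocks in rounds. At the start, each vertex of $X$ has one block, made of all its edges, and the other vertices have none. At any time, $\cF$ is the set of faces whose two sides at each corner lie in a common block. In each round we treat simultaneously all the blocks $P$ for which $\Gamma(P,\cF)$ is not rigid, as follows.
\begin{itemize}
\item If $\Gamma(P,\cF)$ contains no $K_{s,s}$, we \emph{discard} $P$.
\item Otherwise, by genericity, some $C\subseteq P$ with $|C|\ge2s$ makes $\Gamma(C,\cF)$ rigid. We choose a maximal such $C$ uniformly at random, and \emph{split} $P$ into the blocks $C$ and $P\setminus C$.
\end{itemize}
The random choices are independent, so the law of the process is $H$-invariant. Only finitely many operations take place at each vertex, and $\cF$ decreases. Hence the process stabilises on every finite part of $\cB$, and in the limit all the graphs $\Gamma(P,\cF)$ are rigid. It remains to see that the limit $\cF$ is non-empty with positive probability.

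We count the faces removed from $\cF$ by operations at a given vertex $v$. The graphs of the discarded blocks, each taken at the time it is discarded, have disjoint node sets and contain no $K_{s,s}$. Neither does their union, so discarding removes at most $q^2/(4k)$ faces.

Consider a splitting, and suppose that $e\in P\setminus C$ has at least $2^{N-1}$ neighbours in $C$. A solution of \eqref{link equation} on $C\cup\{e\}$ is induced on $C$ by some $Y$. Then $x_e$ and $\xi_e\ct Y$ agree on $2^{N-1}$ independent forms, so they are equal. This contradicts the maximality of $C$. The splitting therefore removes at most
\[
2^{N-1}|P\setminus C|\le\frac{2^{N-1}}{2s}\,|C|\,|P\setminus C|
\]
faces. A pair of nodes is separated at most once, so the sum of $|C|\,|P\setminus C|$ over all splittings at $v$ is at most $2q^2$. Splitting thus removes at most $2^{N-1}q^2/s=q^2/(4k)$ faces.

Altogether, at most $q^2/(2k)$ faces are removed at $v$. The stabiliser of $v$ is transitive on the $q^2$ faces at $v$, so each of them is removed at $v$ with probability at most $1/(2k)$. Summing over its $k$ corners, a face is missing at the start with probability less than $1/2$, and is removed later with probability at most $1/2$.
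\end{proof}

\subsection{Failure of the open mapping property}

\begin{theo}\label{polygon theorem}
If $k\ge6$ is even and $q\ge q_0(k)$, then $H_{k,q}$ does not have the open mapping property.
\end{theo}
\begin{proof}
Let $\gamma$ be as in Lemma~\ref{generic}, with $\FF$ so large that each vertex fails to be generic with probability less than $1/(4k)$. Given $\gamma$ and $M\ge0$, consider the $\cV$-valued cochains $\sigma$ with $\delta\sigma=t^Mc$ on all faces. By Lemma~\ref{exact} they form a coset of the compact group $\ker\delta$, and we choose $\sigma_M$ in it according to Haar measure. The law of $(\gamma,\sigma_M)$ is $H$-invariant. By recording at each face the matrices of its walls and the values on its sides, we regard this law as a measure $\mu_M\in\Prob_H(A^H)$, where $A=\mathrm{GL}_2(\FF)^N\times\cV^k$.

Along a subsequence, $\mu_M$ converges to the law $\mu$ of a pair $(\gamma,\sigma)$. As $t^Mc\to0$ in $\cV$, we have $\delta\sigma=0$ almost surely. Using Lemma~\ref{exact} again, choose $y$ with $\delta y=\sigma$ according to Haar measure. Record at each face the coefficients of $y$ of degrees $-N-1,\dots,-1$ at its corners. These records lie in a finite set $B$, and we obtain a measure $\nu\in\Prob_H((A\times B)^H)$ that projects to $\mu$.

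In a configuration of $(A\times B)^H$, call a face \emph{correct} if
\begin{itemize}
\item at each of its corners, all faces record the same coefficients of $y$;
\item on each of its sides, the coefficients of $\sigma-\delta y$ of degrees $-N,\dots,-1$, computed from the records of this face, are zero.
\end{itemize}
This is a clopen condition, and it holds $\nu$-almost surely. If $H$ has the open mapping property, then some $\mu_M$ is the projection of an invariant measure under which each face is incorrect with probability less than $1/(4kq^2)$. Sample from this measure, and let $X$ be the set of generic vertices all of whose faces are correct. Then $\PP(v\notin X)<1/(2k)$. By Lemma~\ref{cores}, with positive probability there is a core $\cF$ made of correct faces.

At a vertex $v$ where the records agree, let $y'(v)$ be the Laurent polynomial with the recorded coefficients, and put $y'(v)=0$ elsewhere. Write $\sigma_M-\delta y'=\alpha+\alpha^-$, where $\alpha$ collects the terms of non-negative degree. Then
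\[
\delta\alpha+\delta\alpha^-=t^Mc .
\]
On the sides of a face $h\in\cF$, the series $\alpha^-$ only has terms of degree less than $-N$. The operators $\rho_{e,h}$ are polynomials in $t$ of degree less than $N$, so $\delta\alpha^-(h)$ only has terms of negative degree. It follows that $\delta\alpha=t^Mc$ on $\cF$, contrary to Lemma~\ref{no primitive}.
\end{proof}

\section{Random embeddings}\label{sec:embed}

In this section we carry Theorem~\ref{polygon theorem} over to lattices and to random groups. The following notion is that of \cite{Mon}, except that we allow finite fibres instead of requiring injectivity.

\begin{defin}
Let $H$ and $G$ be countable groups. A \emph{random embedding} of $H$ in $G$ is a random map $\phi\colon H\to G$ with $\phi(1)=1$ and with finite fibres, such that for each $h\in H$ the map $x\mapsto\phi(h)^{-1}\phi(hx)$ has the same law as $\phi$.
\end{defin}

\begin{lemma}\label{lattices}
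If $G$ is a lattice in a Lie group $L$, then every discrete subgroup $H$ of $L$ embeds randomly in $G$.
\end{lemma}
\begin{proof}
Let $D$ be a fundamental domain for the left action of $G$, and choose $x\in D$ according to normalised Haar measure. Define $\phi(h)$ by $xh\in\phi(h)D$. The invariance follows from that of the measure on $G\backslash L$. For $g\in G$, the number of points of the coset $xH$ in $gD$ has integral $\operatorname{vol}(D)<\infty$ over $L/H$. So the fibres are almost surely finite.
\end{proof}

\subsection{Transfer of the open mapping property}

\begin{propos}\label{transfer}
If $H$ embeds randomly in $G$ and $G$ has the open mapping property, then so does $H$.
\end{propos}
\begin{proof}
We first spread copies of $H$ over $G$. Let $\Omega$ be the space of pairs $(\psi,u)$, where $\psi\colon H\to G$ has finite fibres and $u\colon H\to[0,1]$ is injective. We give it the $\sigma$-finite measure
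\[
\tau=\Bigl(\sum_{g\in G}\operatorname{law}(g\phi)\Bigr)\otimes\mathrm{Leb}^H .
\]
It is invariant under the left action of $G$ on $\psi$, and under the commuting right action $(\psi,u)h=(\psi(h\,\cdot),u(h\,\cdot))$ of $H$. The latter action is free and has a Borel fundamental domain: enumerate $G$, and require the lexicographic minimum of $(\psi(x),u(x))$ to be attained at $x=1$. So $\Omega/H$ carries a $G$-invariant $\sigma$-finite measure.

Take a Poisson process on $\Omega/H$ with this intensity, and let $S\subseteq\Omega$ be the union of the selected orbits. Let $S_g$ be the set of points of $S$ with $\psi(1)=g$, so that $\EE|S_g|=\tau\{\psi(1)=g\}=1$. Numbering the points of each $S_g$ by increasing $u(1)$, we identify $S$ with a subset of $G\times\NN$. It is equipped with a free right action of $H$, and the law of this structure is $G$-invariant.

Suppose that $a$ is a random labelling of $S$ by an alphabet $A$, and that the law of $(S,a)$ is $G$-invariant. Define a probability measure $\Palm(a)$ on $A^H$ by
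\begin{equation}\label{palm}
\int f\,d\Palm(a)=\EE\sum_{s\in S_1}f\bigl((a(sx))_{x\in H}\bigr).
\end{equation}
This measure is $H$-invariant. Indeed, fix $h\in H$ and $f\ge0$, and for each $s\in S$ send the mass $f((a(shx))_x)$ from the element of $G$ below $s$ to the element below $sh$. By $G$-invariance, the expected masses sent and received by the identity are equal. In the other direction, given $\mu\in\Prob_H(A^H)$, we may label the $H$-orbits of $S$ independently with law $\mu$. No choice of base points is involved, as $\mu$ is invariant, and the resulting labelling has $\Palm(a)=\mu$.

Now let $\mu_n\to\mu$ in $\Prob_H(A^H)$, let $\nu\in\Prob_H((A\times B)^H)$ project to $\mu$, and let $U$ be an open neighbourhood of $\nu$. Let $a_n$ and $(a,b)$ be the labellings of $S$ obtained from $\mu_n$ and $\nu$. Replace $b$ by a constant outside $G\times\{0,\dots,K-1\}$, with $K$ so large that $\Palm(a,b)$ is still in $U$.

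We code $(S,a)$ as a configuration over $G$ in the alphabet $\{0,1\}^{\NN\times H\times G\times\NN}\times A^{\NN}$. At $g$ we record which of the equalities $(g,i)x=(gg',i')$ hold, and the labels of the points $(g,i)$, using a fixed letter for the points outside $S$. Likewise $b$ is a configuration over $G$ in the finite set $B^K$. The law of $(S,a_n)$ converges to that of $(S,a)$.

Among invariant laws in which $S$ has its given distribution, the map $\Palm$ is continuous. To see this, let $f$ be locally constant, depending on the coordinates in a finite set $F\ni1$. Keep in \eqref{palm} only the terms for which $sF$ lies in a large fixed finite subset of $G\times\NN$. The remaining sum is a continuous function of the configuration, and the expected error is small uniformly in the labelling.

The open mapping property of $G$ now gives an index $n$ and an invariant coupling $(S,a_n,b_n)$ with $\Palm(a_n,b_n)\in U$. This measure projects to $\Palm(a_n)=\mu_n$.
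\end{proof}

\subsection{Diffuse polygons}

Let $\lambda$ be the regular representation of $G$. For a finitely supported measure $\nu$ on $G$, or on a group mapping to $G$, we write
\[
\|\nu\|_G=\Bigl\|\sum_g\nu(g)\lambda(g)\Bigr\| .
\]
This is also the norm of right convolution by $\nu$. It is monotone in $\nu$, and unchanged by translation and inversion. It can only increase when $G$ is replaced by a quotient, because return probabilities do.

\begin{defin}\label{diffuse}
An \emph{$\eta$-diffuse $k$-gon} in $G$ is a finitely supported random tuple $(g_i)_{i\in\ZZ/k}$ with $g_1\cdots g_k=1$ such that
\begin{enumerate}
\item $g_i$ and $g_{i+1}$ are independent for each $i$;
\item if $i$ and $j$ are distinct and not adjacent, then the law of $g_{i+1}\cdots g_{j-1}$, conditioned on any value of $(g_i,g_j)$, has norm at most $\eta$.
\end{enumerate}
\end{defin}

The relation $g_1\cdots g_k=1$ shows that condition (2) for $(i,j)$ is equivalent to condition (2) for $(j,i)$.

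\begin{propos}\label{polygon embedding}
Let $k\ge6$ be even. If $G$ contains an $\eta$-diffuse $k$-gon with $\eta<(kq)^{-3}$, then $H=H_{k,q}$ embeds randomly in $G$.
\end{propos}
\begin{proof}
We first construct an invariant random labelling of the edges of $\cB$ in which every face reads a copy of the polygon. Let $\pi$ be the law of the polygon, $\pi_i$ that of $g_i$, and $f$ the density of $\pi$ with respect to $\prod_i\pi_i$. Let $\theta_\emptyset$ be the law of independent labels, with distribution $\pi_i$ on edges of type $i$. Write $f_h$ for $f$ evaluated on the sides of $h$, and for finite $\Lambda\subseteq H$ put
\[
\theta_\Lambda=\Bigl(\prod_{h\in\Lambda}f_h\Bigr)\,\theta_\emptyset .
\]
By condition (1), if we fix the labels of one side of $h$, or of two adjacent sides, then $f_h$ has integral $1$ over the other sides.

Call a set $\Lambda$ \emph{closed} if it contains the shortest element of each coset $hH_i$ that it meets. We claim that if $\Lambda\subsetneq\Lambda'$ are finite and closed, then $\theta_\Lambda$ and $\theta_{\Lambda'}$ have the same marginal on the sides of the faces of $\Lambda$. Take $h\in\Lambda'\setminus\Lambda$ of maximal length. If $h$ is the shortest element of $hH_i$, then no other element of this coset lies in $\Lambda'\setminus\Lambda$, by maximality, or in $\Lambda$, which is closed. So $\Lambda'\setminus\{h\}$ is closed. By Fact~\ref{building}(3), $h$ shares at most two sides with it, and if two, adjacent ones. We can therefore integrate out $f_h$, and the claim follows by induction.

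Taking $\Lambda=\emptyset$ shows that closed sets give probability measures. The balls $H_{\le n}=\{h:|h|\le n\}$ are closed, so there is a unique law $\theta$ on labellings that agrees with $\theta_\Lambda$ on the sides of each finite closed $\Lambda$. The set $H_iH_{\le n}$ lies between $H_{\le n}$ and $H_{\le n+1}$, so it is closed, and it is invariant under $H_i$. Hence $\theta$ is invariant under every $H_i$, and so under $H$.

The labels have product $1$ around each face, and $\cB$ is simply connected. So there is a unique map $\Phi$ from the vertices to $G$ with $\Phi(v_0(1))=1$ such that $e_i(h)$ has label $\Phi(v_{i-1}(h))^{-1}\Phi(v_i(h))$. The map $\phi(h)=\Phi(v_0(h))$ has the required invariance. We have to show that its fibres are finite.

For this we need a Markov property. Let $\Lambda_i$ be the set of those $x$ that are shortest in $H_ix$. It is closed. Indeed, let $x\in\Lambda_i$ and let $x'\ne x$ be the shortest element of $xH_j$. If $|sx'|<|x'|$ for some $s\in H_i$, then $|sx|\le|x'|<|x|$, which is impossible. Now take $s\in H_i\setminus\{1\}$. For $j\ne i$, it is the shortest element of $sH_j$, and it is not in $\Lambda_i$. So $\Lambda_i\cup\{s\}$ is closed, and $s$ shares only its $i$-th side with $\Lambda_i$. The formula for $\theta_\Lambda$ then shows that, given the labels of the faces of $\Lambda_i$, the labels of $s$ have law $\pi$ conditioned on the $i$-th side.

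Let $h=s_1\cdots s_n$ with $n=|h|$ and $s_r\in H_{i_r}$, and put $h_r=s_1\cdots s_r$. For $r'<r$, multiplying $h_{r-1}^{-1}h_{r'}$ on the left by $s_r^{-1}$ increases its length, so $h_{r'}\in h_{r-1}\Lambda_{i_r}$ by Fact~\ref{building}(2). By invariance, the images under $\Phi$ of the faces $h_0,\dots,h_n$ form a Markov chain, in which step $r$ keeps the side of type $i_r$ and resamples the rest.

The states of this chain are tuples $(x_i)\in G^{\ZZ/k}$, to which we give the weight $\pi((x_{i-1}^{-1}x_i)_i)$. On the corresponding $L^2$ space, let $E_i$ be the conditional expectation given $(x_{i-1},x_i)$. The indicator $\chi$ of $\{x_0=1\}$ is a unit vector, and
\[
\PP(\phi(h)=1)=\langle\chi,E_{i_1}\cdots E_{i_n}\chi\rangle .
\]
By condition (1), $E_i$ and $E_{i+1}$ commute. If $i$ and $j$ are distinct and not adjacent, then $\|E_iE_j\|\le\eta$. Indeed, write functions in the ranges of $E_i$ and $E_j$ as $F(x_i,g_i)$ and $F'(x_{j-1},g_j)$. Conditioning on $(g_i,g_j)$ and using (2), we get
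\begin{align*}
|\langle F,F'\rangle|&=\Bigl|\EE\sum_{x\in G}F(x,g_i)\,F'(xg_{i+1}\cdots g_{j-1},g_j)\Bigr|\\
&\le\eta\,\EE\bigl[\|F(\cdot,g_i)\|_2\,\|F'(\cdot,g_j)\|_2\bigr]\le\eta\,\|F\|\,\|F'\| .
\end{align*}

Consider three consecutive terms $i,j,l$ of the sequence $(i_r)$. We claim that $\|E_iE_jE_l\|\le\eta$. As the expression of $h$ is shortest, $j$ differs from $i$ and $l$, so the claim is clear unless $j$ is adjacent to both. In that case $l\ne i$, again by minimality. Then $l=i\pm2$ is not adjacent to $i$, and $E_iE_jE_l=E_jE_iE_l$ has norm at most $\eta$. Therefore
\[
\EE\,|\phi^{-1}(1)|\le\sum_{n\ge0}(kq)^n\eta^{\lfloor n/3\rfloor}<\infty .
\]
By invariance, the fibre through every $h\in H$ is almost surely finite.
\end{proof}

\subsection{Polygons in random groups}

We shall obtain a diffuse polygon by cutting a suitably weighted random relator into $k$ pieces. We need two known properties of random groups. Let $\omega_L$ be the uniform measure on the reduced words of length $L$.

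\begin{fact}[\cite{Gro}, \cite{Oll07}, {\cite[Theorem~1]{Oll05}}]\label{ollivier}
For $m\ge2$ and $0<d<1/2$ there is a constant $C$ such that, with overwhelming probability, a random group $G$ has a $C\ell$-hyperbolic Cayley graph and satisfies $\|\omega_1\|_G\le0.9$.
\end{fact}

Indeed, Ollivier shows that the cogrowth exponent tends to $1/2$. By Grigorchuk's formula, $\|\omega_1\|_G$ then tends to $\sqrt{2m-1}/m\le\sqrt3/2$. The simple random walk on the free group visits the sphere of radius $L$ at some time $t\ge L$, so by symmetry $\omega_L\le\sum_{t\ge L}\omega_1^{*t}$. The fact thus gives
\begin{equation}\label{spheres}
\|\omega_L\|_G\le10\cdot(0.9)^L\qquad\text{for all }L .
\end{equation}

At low density there are too few relators for \eqref{spheres} to control their long subwords. We get around this by adding more relators and then passing back to a sample.

\begin{lemma}[sampling in a hyperbolic group]\label{sampling}
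Given $m$, $C$ and $c_1>0$, there is $c_2>0$ with the following property. Let $Q$ be an $m$-generated group with $C\ell$-hyperbolic Cayley graph. Let $(u_r)_{r\in I'}$ be a finite family of elements of length at most $\ell$, whose empirical measure $\nu'$ satisfies $\|\nu'\|_Q\le e^{-c_1\ell}$. Let $I\subseteq I'$ be a uniformly random subset of a given size $n\ge e^{c_1\ell}$, and let $\nu$ be the empirical measure of $(u_r)_{r\in I}$. Then $\|\nu\|_Q\le e^{-c_2\ell}$ with probability tending to $1$ as $\ell\to\infty$, uniformly in these data.
\end{lemma}
\begin{proof}
Put $a=c_1/(2\log(2m+1))$. Call a sequence $(X_t)_{-T\le t\le T}$ in $Q$ with $X_0=1$ \emph{straight} if
\[
a\,|t-t'|\,\ell\le\dist(X_t,X_{t'})\le|t-t'|\,\ell\qquad\text{for all }t,t'.
\]
By the stability of quasi-geodesics \cite[III.H.1.7]{BH}, applied to the metric divided by $\ell$, the Gromov product $(X_{-T}|X_T)_1$ of a straight sequence is at most a constant times $\ell$. By hyperbolicity there is then $D=D(a,C)$, independent of $T$, such that for each $z\in Q$ one of the products $(z|X_{\pm T})_1$ is at most $D\ell$. Fix $T>2D/a$. For every straight sequence and every $z$, we get
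\begin{equation}\label{escape}
\max\bigl(\dist(z,X_T),\dist(z,X_{-T})\bigr)>\dist(z,1).
\end{equation}

Let $\bar\nu$ and $\bar\nu'$ be the averages of $\nu$ and $\nu'$ with their images under inversion. The ball of radius $\varrho$ has at most $(2m+1)^\varrho$ elements. So for $t\ge1$, the random walk with steps $\bar\nu'$ satisfies
\[
\PP\bigl(\dist(1,X_t)\le at\ell\bigr)\le(2m+1)^{at\ell}\,\|\bar\nu'\|_Q^{\,t}\le e^{-c_1\ell/2}.
\]
Hence the two-sided walk is straight with probability $1-O(e^{-c_1\ell/2})$. The same holds for the walk with steps $\bar\nu$, averaged over $I$. Indeed, each walk uses $2T$ distinct indices with probability $1-O(1/n)$, and conditionally on this event the two walks have the same law.

Given $I$, let $\kappa$ be the supremum over $z$ of the probability that the $\bar\nu$-walk satisfies $\dist(z,X_T)\le\dist(z,1)$. The points $X_T$ and $X_{-T}$ are conditionally independent and equally distributed. So by \eqref{escape}, $\kappa^2$ is at most the conditional probability that the walk is not straight. By Markov's inequality, $\kappa\le e^{-c_1\ell/8}$ with probability tending to $1$.

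Let $K(x,y)=\bar\nu^{*T}(x^{-1}y)$, and let $K_0$ be the restriction of this symmetric kernel to the pairs with $\dist(1,y)\le\dist(1,x)$. The rows of $K_0$ have sum at most $\kappa$, as one sees by taking $z=x^{-1}$, and its columns have sum at most $1$. Since $K\le K_0+K_0^*$ entrywise, Schur's test gives $\|\bar\nu\|_Q^T=\|K\|\le2\sqrt\kappa$. As $\nu\le2\bar\nu$, we may take $c_2=c_1/(20T)$.
\end{proof}

\begin{theo}[buildings in random groups]\label{embedding theorem}
For all $m\ge2$ and $0<d<1/2$ there is an even $k\ge6$ such that, for each fixed $q$, with overwhelming probability $H_{k,q}$ embeds randomly in a random group $G$ at density $d$.
\end{theo}
\begin{proof}
By Proposition~\ref{polygon embedding}, it is enough to find an $\eta$-diffuse $k$-gon in $G$ with $\eta\to0$ as $\ell\to\infty$. All estimates below hold with overwhelming probability, and the implied constants do not depend on $\ell$.

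Put $\beta=2m-1$, and choose $d\le d'<1/2$ with $\beta^{1-2d'}\le1.05$. We first sample a random group $G'$ at density $d'$, and then take as relators of $G$ a uniformly random subfamily of the right size. Thus $G'$ is a quotient of $G$. Let $C$ be given by Fact~\ref{ollivier} at density $d'$, and let $c_2$ be given by Lemma~\ref{sampling} with $c_1=d/100$. Fix an even $k$ with
\begin{equation}\label{choice of k}
k\ge50/d\qquad\text{and}\qquad 2\log\beta<c_2k .
\end{equation}

Write $\ell=\ell_1+\dots+\ell_k$ with $|\ell_i-\ell/k|<1$. Let $\cW_i$ be the set of reduced words of length $\ell_i$ that begin and end with the first generator, so that $|\cW_i|\asymp\beta^{\ell/k}$. Concatenations of such words are reduced. We may therefore regard $\cW=\prod_i\cW_i$ as a set of reduced words of length $\ell$, whose proportion is bounded below. Let $I\subseteq I'$ index the relators of $G$ and of $G'$ that lie in $\cW$. Then $n=|I|\asymp\beta^{d\ell}$ and $|I'|\asymp\beta^{d'\ell}$. Conditionally on $I$ and $I'$, these relators $w^{(r)}$ are independent and uniform in $\cW$.

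We now weight the relators of $G$ so that small sets of pieces become exactly independent. Let $J=\lfloor dk/4\rfloor\ge12$, and let $\cE\subseteq L^2(\cW)$ be spanned by the real functions that depend on at most $J$ pieces. Its dimension is $D=O(\beta^{d\ell/4})$. Let $K_w\in\cE$ represent evaluation at $w$. The transitive group $\prod_i\operatorname{Sym}(\cW_i)$ preserves $\cE$, so $\|K_w\|^2=D$ for all $w$. The operator
\[
\Sigma=\frac1n\sum_{r\in I}K_{w^{(r)}}\otimes K_{w^{(r)}}
\]
on $\cE$ is an average of independent operators whose mean is the identity. Hence $\EE\|\Sigma-\mathrm{id}\|_{\mathrm{HS}}^2\le D^2/n$. As $D^3/n\to0$, we have $\|\Sigma-\mathrm{id}\|\le1/(4\sqrt D)$. The function $F=\Sigma^{-1}\mathbf 1$ then satisfies $\|F-\mathbf 1\|_\infty\le\sqrt D\,\|F-\mathbf 1\|_2\le1/2$, and
\[
\frac1n\sum_{r\in I}F(w^{(r)})F'(w^{(r)})=\langle\mathbf 1,F'\rangle\qquad\text{for all }F'\in\cE .
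\]
Choose $r\in I$ with probability $F(w^{(r)})/n\le2/n$, and let $w_1,\dots,w_k$ be the pieces of $w^{(r)}$. Any $J$ of them are independent and uniform. Their images $g_1,\dots,g_k$ in $G$ have product $1$ and satisfy condition (1) of Definition~\ref{diffuse}.

For condition (2), let $i$ and $j$ be distinct and not adjacent. Exchanging them if necessary, we may assume that the word $u=w_{i+1}\cdots w_{j-1}$ has length $L\le\ell/2$. By convexity of the norm, it is enough to bound the law of $u$ conditioned on $(w_i,w_j)$.

If $u$ has at most $J-2$ pieces, this conditional law is uniform on a set of $\asymp\beta^L$ reduced words. It is then at most $O(1)\,\omega_L$, and its norm tends to zero by \eqref{spheres}.

Otherwise $L\ge(J-1)\lfloor\ell/k\rfloor\ge d\ell/5$ for large $\ell$, by \eqref{choice of k}. Let $\nu$ and $\nu'$ be the empirical measures of the words $w^{(r)}_{i+1}\cdots w^{(r)}_{j-1}$ over $I$ and $I'$. By Chernoff's inequality and a union bound, each word occurs $O(\ell+\beta^{d'\ell-L})$ times over $I'$. Since $L-d'\ell\le(1-2d')L$, this gives
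\[
\nu'\le O\bigl(1+\ell\beta^{L-d'\ell}\bigr)\,\omega_L\le O(\ell)\,(1.05)^L\,\omega_L .
\]
By \eqref{spheres} for $G'$, we get $\|\nu'\|_{G'}\le O(\ell)(0.945)^L\le e^{-L/20}\le e^{-c_1\ell}$. Given the relators of $G'$ and the number $n$, the set $I$ is a uniformly random subset of $I'$ of size $n\ge e^{c_1\ell}$. Lemma~\ref{sampling} thus yields $\|\nu\|_G\le\|\nu\|_{G'}\le e^{-c_2\ell}$. Finally, $(w_i,w_j)$ is uniform, so the conditional law of $u$ is at most $2|\cW_i||\cW_j|\,\nu$. Its norm is $O(\beta^{2\ell/k}e^{-c_2\ell})$, which tends to zero by \eqref{choice of k}.
\end{proof}

\section{$G$-$L_p$ lattices without a model companion}\label{sec:model}

We refer to \cite{BBHU} for continuous logic. Following \cite{Sci}, a \emph{$G$-$L_p$ lattice} is an $L_p$ lattice with an action of $G$ by Banach-lattice automorphisms. It is a structure in the language of Banach lattices with a function symbol for each element of $G$. Taking a product with $[0,1]$ embeds any such structure in an atomless one. So if $T_G$ has a model companion $T^*$, then every $G$-$L_p$ lattice embeds in a model of $T^*$, and the models of $T^*$ are existentially closed among $G$-$L_p$ lattices.

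The next proposition adapts one direction of Theorem~\ref{gst}.

\begin{propos}\label{companion open}
If $T_G$ has a model companion for some $p$, or if $\PMP_G$ has one, then $G$ has the open mapping property.
\end{propos}
\begin{proof}
Let $\mu_n\to\mu$ in $\Prob_G(A^G)$, let $\nu\in\Prob_G((A\times B)^G)$ project to $\mu$, and let $U$ be a neighbourhood of $\nu$. Suppose that $T_G$ has a model companion $T^*$. Embed $L^p(A^G,\mu_n)$ in a model $M_n$ of $T^*$, and let $M$ be a non-principal ultraproduct of the $M_n$. Then $M$ is a model of $T^*$, hence existentially closed. The indicators of clopen sets $C\subseteq A^G$ give elements $\chi_C\in M$, which generate a copy of $L^p(A^G,\mu)$.

The element $u=\chi_{A^G}$ is positive, invariant and of norm $1$. Its components form a probability algebra, with measure $\|\cdot\|^p$, on which $G$ acts preserving the measure. Let $Z$ be the Stone space of this algebra. By Kakutani's representation theorem, $M=L^p(Z)\oplus u^\perp$ as a $G$-$L_p$ lattice, with $u$ the constant function $1$. The elements $\chi_C$ define an equivariant map $a\colon Z\to A^G$ with law $\mu$. In the same way we obtain $u_n\in M_n$ and $a_n\colon Z_n\to A^G$ with law $\mu_n$.

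Disintegrate $\nu$ over $\mu$ into measures $\nu_x$ on $B^G$, and give $Z'=Z\times B^G$ the invariant measure $\int\delta_z\otimes\nu_{a(z)}\,dz$. Then $M'=L^p(Z')\oplus u^\perp$ is an extension of $M$. Identify $B$ with a subset of $[0,1]$, and let $b\in L^p(Z')$ be the $B$-coordinate at the identity. Then $0\le b\le u$, and $(a,(gb)_{g\in G})$ has law $\nu$.

Rounding to a nearest point of $B$ is continuous at the points of $B$. So $\nu$ has a neighbourhood $U'$ in $\Prob_G((A\times[0,1])^G)$ that is sent into $U$ by rounding. We may take $U'$ to be defined by finitely many strict inequalities on integrals
\[
\int\chi_C\,\psi(g_1b,\dots,g_rb)^p=\|\chi_C\wedge\psi(g_1b,\dots,g_rb)\|^p ,
\]
where $\psi\colon[0,1]^r\to[0,1]$ is built from the coordinates and the constant $1$ by vector lattice operations. This is possible because such functions are uniformly dense among the continuous ones. These inequalities, with $x^+\wedge u$ in place of $b$, form a quantifier-free condition on $x$ with parameters in $M$, and it is satisfied in $M'$. It is therefore satisfied in $M$, and by \L o\'s's theorem its counterpart is satisfied in some $M_n$. This gives $0\le b_n\le u_n$ such that the law of $(a_n,(gb_n)_{g\in G})$ lies in $U'$. Rounding $b_n$, we obtain an element of $U$ that projects to $\mu_n$.

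For $\PMP_G$ the argument is the same, with probability algebras in place of lattices and a partition indexed by $B$ in place of the function $b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $k$ be given by Theorem~\ref{embedding theorem}, and put $q=q_0(k)$. With overwhelming probability, $H_{k,q}$ embeds randomly in $G$. By Theorem~\ref{polygon theorem} and Proposition~\ref{transfer}, $G$ does not have the open mapping property. Proposition~\ref{companion open} then rules out a model companion of $\PMP_G$, and of $T_G$ for every $p$.
\end{proof}

For lattices we use the following special case of Kapovich's theorem on even-sided polygons of finite groups.

\begin{fact}[\cite{Kap}]\label{kapovich}
For even $k\ge6$ and any $q$, the group $H_{k,q}$ has a discrete faithful representation in the isometry group of a real hyperbolic space of finite dimension.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{second}]
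The first case follows from Theorem~\ref{polygon theorem} and Proposition~\ref{companion open}. For the second, fix $H=H_{6,q_0(6)}$. By Fact~\ref{kapovich}, for all large $n$ it is a discrete subgroup of $\mathrm{SO}(n,1)$, and hence of $\mathrm{SU}(n,1)$ and $\mathrm{Sp}(n,1)$. By Lemma~\ref{lattices}, it embeds randomly in every lattice of these groups. We conclude by Propositions~\ref{transfer} and~\ref{companion open}.
\end{proof}

These results do not characterise the groups that have a model companion. Lemma~\ref{cores} needs $q$ to be very large compared with $k$. Some lower bound is necessary, since $H_{k,2}$ is virtually a surface group, but ours leaves a wide gap. In particular, the method says nothing about lattices in $\mathrm{SO}(4,1)$, or about generic presentations with $m$ generators and a fixed number $r\ge m$ of long relators. These are natural test cases for the converse of the second part of Theorem~\ref{gst}.

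\begin{question}
If $T_G$ has a model companion, must $G$ be approximately treeable?
\end{question}

\end{document}
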